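\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assu}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}\def\EE{\mathbb{E}}
\def\cH{\mathcal{H}}\def\cG{\mathcal{G}}\def\cD{\mathcal{D}}\def\cM{\mathcal{M}}\def\cI{\mathcal{I}}
\def\bH{\mathbf{H}}\def\Hb{H_{\rm b}}\def\He{H_{\rm e}}
\def\Ch{{\rm Ch}}\def\tr{{\rm Tr}\,}\def\im{{\rm Im}\,}\def\re{{\rm Re}\,}

\begin{document}

\title{Disorder-Induced Quantization of the Two-Terminal Conductance of Interacting Quantum Hall Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study weakly interacting lattice fermions on a Hall bar whose edges carry any number of counterpropagating modes. The bar is weakly coupled to an insulating substrate, with no states near the Fermi level. For clean edges the two-terminal conductance is not a topological quantity. We prove that arbitrarily weak edge disorder makes it one: at zero temperature, and for interactions below a threshold that depends on the disorder and on the substrate, it is almost surely equal to $e^2/h$ times the modulus of the bulk Chern number, assumed to be nonzero. The current is computed from the many-body dynamics, with the long-time limit taken at fixed bias. The main step is a one-sided Lieb--Robinson bound: in a time $t$, signals move against the net chirality of the edge by at most a small power of $t$.
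\end{abstract}

\tableofcontents

\section{Introduction}

\noindent{\bf Transport in a Hall bar.} The bulk Hall conductance of a gapped system is a topological invariant, both for free fermions \cite{ASS} and in the presence of interactions \cite{HM,GMP,BBDF}. For free fermions it equals the difference $n_+-n_-$ between the numbers of right-moving and left-moving modes on an edge \cite{Hat,KRS,EG}. Mastropietro and Porta \cite{MP}, extending \cite{AMP}, proved that this signed count survives weak interactions, for translation-invariant edges with any number of modes. Their proof identifies the edge with a multi-channel Luttinger liquid.

A two-terminal experiment measures something else: the current along the bar, divided by the voltage between its ends. This coincides with the Hall conductance if all the modes of an edge move in the same direction \cite{Hal,Bu}. For two identical clean edges, Landauer's formula gives instead $n_++n_-$, and Luttinger liquid theory predicts that interactions turn this integer into a non-universal number. Kane, Fisher and Polchinski \cite{KFP,KF}, whose main concern was the fractional effect, proposed that the observed quantization is due to random scattering between the modes. The question is raised in the introduction of \cite{MP}, but it lies outside the scope of that work, where conservation of momentum along the edge is essential.

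Without interactions the mechanism is understood. Disorder localizes the counterpropagating modes in pairs and leaves $|n_+-n_-|$ perfect channels; see \cite{BJK}, and \cite{LSS,Bal} for mathematical results. Also for free fermions, edges with quasi-periodic disorder are studied in \cite{CMP}, and the edge response is derived from the dynamics in \cite{PS}. We know of no rigorous result on the conductance that covers interactions, randomness and counterpropagating modes together.

\medskip

\noindent{\bf Results of this paper.} We prove that disorder quantizes the two-terminal conductance of interacting lattice models in an integer Hall phase. The disorder is bounded and can be as weak as we wish. The number of edge modes is arbitrary, and no condition is placed on their Fermi momenta. Linear response is not assumed: we apply a voltage $V$ to the ground state, and show that the long-time average of the current is almost surely
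\[
\frac{|\Ch|}{2\pi}\,V+O(V^2)\;,
\]
where $\Ch\neq0$ is the Chern number and $e=\hbar=1$. We also prove that the interacting edge has a sub-ballistic light cone in the upstream direction. This second result is an operator norm bound, so it holds in every state.

The results have three limitations. First, the allowed strength of the interaction depends on the disorder. Second, fractional states are not covered. Third, each orbital of the sample is coupled, arbitrarily weakly, to a gapped chain of free fermions, and the allowed interaction depends on this coupling too. We call the chains the substrate. They absorb carriers with energies far from the Fermi level, and they do not damp the edge modes near it; see Remark \ref{rem:sub}. We do not prove the theorem for a strictly isolated bar.

\medskip

\noindent{\bf Localization and rare regions.} A long random edge contains resonances that are much narrower than the interaction strength, and that are coupled to a gapless continuum. We do not know how to treat them perturbatively, and we do not try. We look instead for segments of the edge that contain no such resonance, and show that each of them acts as a valve, whatever happens on its two sides.

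Rare insulating segments have been used to bound transport in disordered chains with sparse interactions \cite{DHO,NR} or at strong disorder \cite{DGHP}. Our segments cannot be insulating, because the chiral modes pass through them. This turns out to help: the chiral flow carries excitations away before the interaction can accumulate, so no many-body diagonalization is needed. Other tools that we borrow are the a priori bounds of the fractional moment method \cite{AENSS}, positive commutators for edge states \cite{FGW}, the derivation of many-body propagation bounds from single-particle ones \cite{GNRS}, and the norm-convergent perturbation theory for fermions with time-integrable propagators \cite{BM,FMU}.

\medskip

\noindent{\bf Outline of the proof.} We first prove two facts about the free random edge. Its Green function decays in the upstream direction. Its diagonal entries have a finite moment of order larger than one, uniformly up to the real axis; this excludes narrow resonances, and it is where $\Ch\ne0$ enters. Together these facts produce segments of length $\ell$ that attenuate upstream signals by $e^{-\kappa\ell}$, and that occur with probability at least $e^{-\epsilon\ell}$, with $\kappa/\epsilon$ as large as we wish. We then show that the attenuation survives weak interactions. Finally, conservation of charge and energy expresses the two-terminal current in terms of the Hall current of the gapped bulk.

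\medskip

\noindent{\bf Structure of the paper.} Sections \ref{sec:model} and \ref{sec:curr} define the model and the current, and Section \ref{sec:main} states the results. Section \ref{sec:one} contains the single-particle analysis. Section \ref{sec:LR} proves the one-sided Lieb--Robinson bound, and Section \ref{sec:bulk} computes the bulk current. The main theorem is proved in Section \ref{sec:proof}.

\section{The model}\label{sec:model}

\subsection{The single-particle Hamiltonian}

Let $\Hb$ be a self-adjoint, translation-invariant operator on $\ell^2(\Z^2;\C^M)$, with $\Hb(x;y)=0$ for $|x-y|>\sqrt2$. The Fermi level is set to zero. The letters $a,b$ denote orbitals, that is, pairs made of a site and an internal index. We write $(a_1,a_2)$ for the site of $a$.

The clean lower edge is described by an operator $\He$ on the half-plane $x_2\ge0$. It is the restriction of $\Hb$, plus a self-adjoint, translation-invariant term of range one acting on the row $x_2=0$. Inside a gap of $\Hb$, the Bloch fibers of $\He$ have isolated eigenvalues. These can be arranged locally into analytic branches $\varepsilon_\omega(k)$, with orthonormal analytic eigenvectors $\xi_\omega(k;x_2)$. The \emph{edge modes at energy $E$} are the solutions of $\varepsilon_\omega(k_\omega)=E$, counted with multiplicity, and $v_\omega=\varepsilon_\omega'(k_\omega)$ are their velocities. The upper edge is defined in the same way on $x_2\le0$, with its own boundary term.

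The Hall bar is $\Z\times\{0,\ldots,W\}$. Its single-particle Hamiltonian is the restriction of $\Hb$, plus the two boundary terms, plus random Hermitian $M\times M$ matrices $U_j$ and $\widetilde U_j$ acting on the sites $(j,0)$ and $(j,W)$, $j\in\Z$.

\begin{assu}\label{assu} There is $\delta\in(0,1]$ with the following properties.
\begin{itemize}
\item[a)] The spectrum of $\Hb$ does not meet $[-\delta,\delta]$. The projection $P=\mathbf 1(\Hb<0)$ has Chern number $\Ch\neq0$.
\item[b)] On each edge, and for each $E\in[-\delta,\delta]$, the modes at energy $E$ have nonzero velocities, and their boundary values $\xi_\omega(k_\omega;0)\in\C^M$ are linearly independent.
\item[c)] The matrices $U_j,\widetilde U_j$ are independent and identically distributed. Their law has a bounded, compactly supported density on the Hermitian matrices, which is positive near zero.
\end{itemize}
\end{assu}

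\begin{rem}\label{rem:assu}
\begin{itemize}
\item[a)] Let $n_\pm$ be the number of modes with $\pm v_\omega>0$. By the bulk-edge correspondence \cite{Hat,KRS,EG}, $n_+-n_-$ equals $|\Ch|$ on one edge and $-|\Ch|$ on the other. Exchanging the edges if necessary, we suppose that $n_+>n_-$ on the lower one.
\item[b)] The velocities are nonzero for a generic Fermi level and small $\delta$. Linear independence can always be arranged by enlarging the unit cell. Indeed, modes with the same momentum have independent boundary values, since an edge state vanishing on the row $x_2=0$ would extend by zero to a bulk state in the gap. Modes with different momenta are separated by a Vandermonde determinant, once enough consecutive columns are grouped together. Longer hoppings are included in the same way.
\item[c)] Thus, condition c) says that all single-particle couplings within a boundary cell fluctuate. Some mixing of the modes is necessary: for two decoupled layers with Chern numbers $2$ and $-1$ the conductances would add up to $3/2\pi$.
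\end{itemize}
\end{rem}

\subsection{The substrate}

Let $\nu\ge0$ be an even, smooth, compactly supported function. Let $K$ be the Jacobi matrix on $\ell^2(\mathbb N)$, and $\phi$ the multiple of the first basis vector, such that $\nu(E)dE$ is the spectral measure of $K$ in $\phi$. We attach a copy $(K_a,\phi_a)$ of this chain to every orbital. If $H$ is a Hamiltonian for the sample, we set
\[
\bH=H\oplus\bigoplus_aK_a+\sum_a\big(|\phi_a\rangle\langle\delta_a|+|\delta_a\rangle\langle\phi_a|\big)\;.
\]
By the Schur complement formula, the compression of $(\bH-z)^{-1}$ to the sample is
\begin{equation}\label{eq:schur}
(H-\zeta(z))^{-1}\;,\qquad \zeta(z)=z+\int\frac{\nu(E)}{E-z}\,dE\;.
\end{equation}
The function $\zeta$ is smooth on the closed upper half-plane. There $\im\zeta(z)\ge\im z$, and $\im\zeta(E+i0)=\pi\nu(E)$. Let $E_*$ bound the norms of $\Hb$ and of the disordered half-plane Hamiltonians.

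\begin{assu}\label{assu2}
The function $\nu$ vanishes on $[-\delta_0,\delta_0]$ for some $\delta_0>0$, and it is positive for $\delta/2\le|E|\le E_*+1$. Moreover, $|\zeta(z)-z|\le\delta/4$ for all $z\notin\R$.
\end{assu}

\begin{rem}\label{rem:sub}
The last condition is met by multiplying $\nu$ by any sufficiently small constant. Since $\zeta$ is real on $[-\delta_0,\delta_0]$, all the $n_++n_-$ clean edge modes remain undamped near the Fermi level. In the Euclidean theory, the substrate replaces $ik_0$ by $ik_0(1+\int\nu(E)(E^2+k_0^2)^{-1}dE)$. This is a wave function renormalization, up to terms that are irrelevant in the renormalization group sense.
\end{rem}

\subsection{The many-body Hamiltonian and its ground states}

Let $c(f),c^*(f)$ be the fermionic operators of sample and substrate, with $c(f)$ antilinear in $f$. We write $c_a=c(\delta_a)$ and $n_a=c_a^*c_a$, and $c^\#$ stands for $c$ or $c^*$. The Hamiltonian is
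\[
\cH=d\Gamma(\bH)+\lambda\mathcal V\;,\qquad \mathcal V=\sum_{a,b}w_{ab}\Big(n_a-\frac12\Big)\Big(n_b-\frac12\Big)\;,
\]
where $d\Gamma$ denotes second quantization and the sum runs over the orbitals of the sample. The kernel $w$ is real, translation-invariant and of finite range. We use the same definition on the half-plane and on the plane.

All these Hamiltonians have bounded terms of finite range. Hence they generate a dynamics $\tau_t$, which is the norm limit of the finite-volume ones. It satisfies the usual Lieb--Robinson bound $\|[\tau_t(A),c_a^\#]\|\le C_Ae^{C|t|-{\rm dist}(a,\,{\rm supp}A)}$ for even local $A$; see \cite{NSY}. By a \emph{ground state} we mean any weak-$*$ limit point, as $L\to\infty$, of lowest-energy states of the system restricted to $[-L,L]^2$, with chains of length $L$. The generator of the dynamics is nonnegative in its GNS representation \cite{BR}. No uniqueness is assumed.

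\section{Lattice current, conductance and conservation laws}\label{sec:curr}

For a set of sites $Z$, let $Q_Z$ count the particles in $Z$ and in the chains attached to $Z$. The current leaving $Z$ is
\[
J_Z=-i[\cH,Q_Z]=\sum_{x\in Z,\,y\notin Z}j_{xy}\;,\qquad j_{xy}=i\,c_x^*H(x;y)c_y-i\,c_y^*H(y;x)c_x\;.
\]
Here $c_x$ is the vector of the $M$ operators at $x$. We write $Q$ and $J$ when $Z$ is the left half of the bar, $x_1\le0$. If $J_Z$ is a finite sum, its expectation vanishes in every ground state, because in finite volume it is a time derivative.

Let $\langle\cdot\rangle$ be a ground state of the bar. At time zero we raise the potential of the left half by $V$, and we let $\tau^V_t$ be the dynamics of $\cH+VQ$. The \emph{two-terminal current} is
\begin{equation}\label{eq:I}
\cI_{t,W}(V)=\frac1t\int_0^t\langle\tau_s^V(J)\rangle\,ds\;.
\end{equation}
The next proposition allows us to move the section through which the current is measured.

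\begin{prop}[Deformation of the section.]\label{prp:def}
We have $V\cI_{t,W}(V)\ge0$. If $Z$ differs from the left half of the bar by a finite set $S$, then
\begin{equation}\label{eq:def}
\Big|\cI_{t,W}(V)-\frac1t\int_0^t\langle\tau_s^V(J_Z)\rangle\,ds\Big|\le\frac{C|S|}t+\frac{V\cI_{t,W}(V)}{\delta_0}\;.
\end{equation}
\end{prop}

\begin{proof}
It suffices to work in finite volume. Since $\cH+VQ$ is conserved, the expectation of $\cH-\min\cH$ at time $t$ is $tV\cI_{t,W}(V)$. This proves the first claim.

Let $\mathcal K_a$ and $\mathcal N_a$ be the energy and the particle number of the truncated chain at $a$. The eigenvalues of the truncated Jacobi matrix are zeros of an orthogonal polynomial for $\nu$, so at most one of them lies in $(-\delta_0,\delta_0)$. If $\mathcal N^0$ is the number of negative ones, it follows that
\[
\pm(\mathcal N_a-\mathcal N^0)\le\delta_0^{-1}(\mathcal K_a-\min\mathcal K_a)+1\;.
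\]
Decoupling the chains attached to $S$ changes $\cH$ by at most $C|S|$ in norm. Therefore
\[
\sum_{a\in S}(\mathcal K_a-\min\mathcal K_a)\le\cH-\min\cH+C|S|\;.
\]
Thus the expectation of $Q-Q_Z$ changes by at most $C|S|+\delta_0^{-1}tV\cI_{t,W}(V)$ between the times $0$ and $t$. Its time derivative is the expectation of $J_Z-J$.
\end{proof}

\section{Main results and sketch of the proof}\label{sec:main}

\subsection{Main results}

\begin{thm}[Quantization of the two-terminal conductance.]\label{thm:main}
Under Assumptions \ref{assu} and \ref{assu2} there are non-random constants $\lambda_0,V_0,C>0$ such that the following holds for almost every realization of the disorder. For all $|\lambda|\le\lambda_0$ and $|V|\le V_0$, for any widths $W=W(t)$ with $(\log t)^2\le W\le t^{1/2}$, and for any choice of the ground states,
\[
\limsup_{t\to\infty}\Big|\cI_{t,W}(V)-\frac{|\Ch|}{2\pi}\,V\Big|\le CV^2\;.
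\]
In particular, with either the upper or the lower limit in $t$,
\[
\lim_{V\to0}\lim_{t\to\infty}\frac{\cI_{t,W}(V)}V=\frac{|\Ch|}{2\pi}\;.
\]
\end{thm}

The second result concerns the half-plane $x_2\ge0$, where the net chirality points to the right.

\begin{thm}[One-sided Lieb--Robinson bound.]\label{thm:LR}
Under the same assumptions, for every $\alpha>0$ there is $\lambda_\alpha>0$ such that the following holds almost surely, for all $R$ large enough and all $|\lambda|\le\lambda_\alpha$. If $A$ is an even local observable of the sample, supported in $x_1\le-R$, and if $a_1\ge0$, then
\[
\|[\tau_t(A),c_a^\#]\|\le(1+t)\,R^{-\alpha}\|A\|\qquad\text{for all }t\ge0\;.
\]
\end{thm}

\begin{rem}
\begin{itemize}
\item[a)] The constant $\lambda_0$ depends on the clean model, on the law of the disorder and on $\nu$. It does not depend on $t$, $W$ or $V$.
\item[b)] The lower bound on $W$ suppresses tunneling between the two edges. The upper bound makes the polarization of the bulk, caused by switching on the voltage, negligible in (\ref{eq:I}).
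\item[c)] Theorem \ref{thm:LR} says that a signal needs a time of order at least $R^\alpha$ to travel a distance $R$ upstream. On the clean free edge with $n_->0$, a time of order $R$ is enough.
\end{itemize}
\end{rem}

\subsection{Sketch of the proof}

Take $R\simeq t^{1/4}$. By Theorem \ref{thm:LR}, up to time $t$ the lower edge does not feel the voltage step at $x_1=-R$. Likewise, the upper edge does not feel it at $x_1=R$. We therefore replace the section $x_1=0$ by one that leaves the lower edge at $-R$, runs along the middle of the bar, and reaches the upper edge at $R$. Proposition \ref{prp:def} controls the error, since $RW\ll t$. The new section responds to the voltage only where it crosses the step. This happens deep in the gapped bulk, where the response is the Hall current.

To see why Theorem \ref{thm:LR} holds, conjugate the single-particle Hamiltonian with $e^{\kappa x_1}$. A mode with velocity $v$ acquires the decay rate $\kappa v$. If all the modes near the Fermi level move to the right, and the substrate damps the other energies, then the weighted propagator is integrable in time. Weak interactions can then be included by a Gronwall argument that is uniform in time. Most of the work consists in showing that a random edge with $n_->0$ contains enough segments with this property.

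Below, $C$ and $c$ are positive constants that may change from line to line. They never depend on $t$, $W$, $\lambda$, $V$, on the spectral parameter or on the realization of the disorder.

\section{Single-particle analysis of the disordered edge}\label{sec:one}

In this section there is no substrate, and $H=\He+\sum_jU_j$ acts on the half-plane. For $Y\subset\Z$ let $\pi_Y$ be the projection onto the columns $x_1\in Y$. Let $p_j$ be the projection onto the site $(j,0)$, and $p=\sum_jp_j$. Extending wave functions by zero, we have
\begin{equation}\label{eq:D}
\Hb\psi=H\psi+Dp\,\psi\;,
\end{equation}
with $D$ uniformly bounded and of finite range. The spectral parameter varies in
\[
\cD=\{z:\ |\re z|\le\delta,\ 0<\im z\le1\}\;.
\]
For an interval $I\subset\Z$ with at least two points, let $\partial I$ be the set of its finite endpoints. We use absorbing boundary conditions:
\[
G_I(z)=(\pi_IH\pi_I-i\pi_{\partial I}-z)^{-1}\ \text{ on }{\rm Ran}\,\pi_I\;,\qquad G=G_\Z\;.
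\]
For $I=[l,r]$, the \emph{upstream transmission} is $T_I=\|\pi_lG_I\pi_r\|$. It depends only on the disorder in $I$. From $\im G_I=G_I^*(\im z+\pi_{\partial I})G_I=G_I(\im z+\pi_{\partial I})G_I^*$ we get
\begin{equation}\label{eq:ward}
\|\pi_{\partial I}G_I\pi_{\partial I}\|\le1\;,\qquad \|\pi_{\partial I}G_Ip_j\|^2,\ \|p_jG_I\pi_{\partial I}\|^2\le\|p_jG_Ip_j\|\;.
\end{equation}
We set $H_\kappa=e^{-\kappa x_1}He^{\kappa x_1}$, and we will repeatedly use the following fact. Suppose that $H_\kappa-z$ is uniformly bounded below on a connected subset of the upper half-plane that contains points of large modulus. Then it is invertible there, by continuity. By analytic continuation, its inverse has kernel $e^{-\kappa(x_1-y_1)}G(z)(x;y)$.

\subsection{A priori bounds}

\begin{prop}[Factorization and fractional moments.]\label{prp:apr}
Let $z\in\cD$.
\begin{itemize}
\item[a)] Let $I'=[l,r]\subset I$, and let $Y,Y'\subset I$ lie strictly to the left and strictly to the right of $I'$, respectively. Then, with $I^-=I\cap(-\infty,r]$,
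\begin{equation}\label{eq:fac}
\|\pi_YG_I\pi_{Y'}\|\le C\,\|\pi_YG_{I^-}\pi_{\{l-1,l\}}\|\;T_{I'}\;\|\pi_{\{r,r+1\}}G_I\pi_{Y'}\|\;.
\end{equation}
\item[b)] Suppose only that the $U_j$ are independent, with values in a fixed ball and with densities bounded by $B$. Then, for all $I$ and all $j,j'\in I$,
\begin{equation}\label{eq:apr}
\PP(\|p_jG_Ip_{j'}\|>s)\le C_B/s\;,\qquad \EE\|\pi_jG_I\pi_{j'}\|^{1/2}\le C_B\;.
\end{equation}
The first bound holds conditionally on all the variables other than $U_j,U_{j'}$.
\end{itemize}
\end{prop}

\begin{proof}
a) Let $\psi=G_I\pi_{Y'}\varphi$. Then $\pi_{I^-}\psi=G_{I^-}f$, where $f$ is supported on the column $r$ and $\|f\|\le C\|\pi_{\{r,r+1\}}\psi\|$. This bounds the left side of (\ref{eq:fac}) by $C\|\pi_YG_{I^-}\pi_r\|\,\|\pi_{\{r,r+1\}}G_I\pi_{Y'}\|$. The same argument for $G_{I^-}^*\pi_Y$, restricted to $I'$, gives $\|\pi_rG_{I^-}^*\pi_Y\|\le CT_{I'}\|\pi_{\{l-1,l\}}G_{I^-}^*\pi_Y\|$.

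b) Let $q$ project onto the sites $(j,0)$ and $(j',0)$. We integrate first over a common shift of $U_j$ and $U_{j'}$ by a multiple $u$ of the identity. By the Schur formula $qG_Iq=(u+A)^{-1}$, where $A$ is a matrix of size at most $2M$ with $\im A<0$. For such matrices, the set of real $u$ with $\|(u+A)^{-1}\|>s$ has measure at most $C_M/s$ \cite[Lemma 3.1]{AENSS}. This proves the first bound.

Put $q_i=\pi_i$ for $i\in\partial I$, and $q_i=p_i$ otherwise. If $\psi=G_If$, then by (\ref{eq:D}) the vector $(\Hb-z)\psi-f$ is obtained from the $q_i\psi$ by a bounded operator of finite range. The Combes--Thomas estimate for $\Hb$ gives
\[
\|\pi_j\psi\|\le C\sum_{i\in I}e^{-c|j-i|}\big(\|\pi_if\|+\|q_i\psi\|\big)\;.
\]
Using this for $G_I$ and then for $G_I^*$, we find
\[
\|\pi_jG_I\pi_{j'}\|\le C+C\sum_{i,i'\in I}e^{-c|j-i|-c|j'-i'|}\|q_iG_Iq_{i'}\|\;.
\]
The second bound now follows from the first one and from (\ref{eq:ward}).
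\end{proof}

\subsection{Mirrors for the upstream modes}

We construct weak potentials that reflect each left-moving mode into a right-moving one.

\begin{prop}[Existence of mirrors.]\label{prp:mir}
For each $E_0\in[-\delta,\delta]$ there are matrices $U_j^\circ$ and constants $\eta,c,C>0$ such that the events $\cM_j=\{\|U_j-U_j^\circ\|\le\eta\}$ have probability in $[c,1/2]$, and such that the following holds for $z\in\cD$ with $|\re z-E_0|\le\eta$.
\begin{itemize}
\item[a)] If $\cM_j$ holds for all $j\in\Z$, then for all $j$ and all $d\ge0$
\begin{equation}\label{eq:mir}
\|\pi_jG\pi_{j+d}\|\le Ce^{-cd}\;,\qquad \|\pi_{j+d}G\pi_j\|\le C(1+d)\;,\qquad \tr p_j\im G\ge c\;.
\end{equation}
\item[b)] If $\cM_j$ holds for all $j$ in a finite interval $I$, then $T_I\le Ce^{-c|I|}$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{The potential.} Consider the modes at energy $E_0$. Pair each left-moving mode with a different right-moving one. At least one right-moving mode remains unpaired. Let $\Gamma_{\omega\omega'}=1$ if $\omega$ and $\omega'$ are paired, and $\Gamma_{\omega\omega'}=0$ otherwise. By Assumption \ref{assu} b) there are $\xi^\vee_\omega\in\C^M$ with $\langle\xi^\vee_\omega,\xi_{\omega'}(k_{\omega'};0)\rangle=\delta_{\omega\omega'}$. For a small $s>0$ we set
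\[
U_j^\circ=s\sum_{\omega,\omega'}\Gamma_{\omega\omega'}\,e^{i(k_\omega-k_{\omega'})j}\,|\xi^\vee_\omega\rangle\langle\xi^\vee_{\omega'}|\;,\qquad H^\circ=\He+\sum_jU_j^\circ\;.
\]
For $s$ and $\eta$ small, the claim on $\PP(\cM_j)$ follows from Assumption \ref{assu} c).

\emph{A positive commutator.} The velocity $\dot X=i[H,x_1]$ does not depend on the $U_j$. Let $\|\psi\|=1$ and $\|(H^\circ-E_0)\psi\|\le s^2$. We claim that $\langle\psi,\dot X\psi\rangle\ge c$ if $s$ is small. For functions $f_\omega(q)$ on $|q|\le s^{3/4}$, define the isometry
\[
(\mathcal Uf)(x)=\sum_\omega\int\frac{dq}{\sqrt{2\pi}}\,f_\omega(q)\,e^{i(k_\omega+q)x_1}\xi_\omega(k_\omega+q;x_2)\;.
\]
Its range is invariant under $\He$. On the orthogonal complement $|\He-E_0|\ge cs^{3/4}$, because the velocities are nonzero. As $\|(\He-E_0)\psi\|\le Cs$, we have $\psi=\mathcal Uf+O(s^{1/4})$ with $f=\mathcal U^*\psi$. Taylor expansion in $q$ and Parseval's identity give, with $v={\rm diag}(v_\omega)$,
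\[
\mathcal U^*(H^\circ-E_0)\,\mathcal U=vq+s\Gamma+O(s^{3/2})\;,\qquad \mathcal U^*\dot X\,\mathcal U=v+O(s^{3/4})\;.
\]
The part of $\psi$ outside the range of $\mathcal U$ enters $\mathcal U^*(H^\circ-E_0)\psi$ only through the $U_j^\circ$. Hence $\|(vq+s\Gamma)f\|\le Cs^{5/4}$. On a pair of modes, $vq+s\Gamma$ is a $2\times2$ matrix with norm at most $C(|q|+s)$. Its determinant has modulus $s^2+|v_\omega v_{\omega'}|q^2$, since the velocities have opposite signs. So this matrix is bounded below by $cs$, and the paired components of $f$ are $O(s^{1/4})$. All the other components have positive velocity, which proves the claim.

Now fix $s$. Split an arbitrary vector into its component in the spectral subspace $|H^\circ-E_0|\le s^2$ and a remainder, of norm at most $s^{-2}\|(H^\circ-E_0)\psi\|$. We obtain
\begin{equation}\label{eq:mourre}
\langle\psi,\dot X\psi\rangle\ge c\|\psi\|^2-C\|(H-E)\psi\|^2
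\end{equation}
for $H=H^\circ$ and $E=E_0$. With new constants independent of $\eta$, this remains true if $\|H-H^\circ\|\le\eta$ and $|E-E_0|\le\eta$, for $\eta$ small.

\emph{Proof of a).} We have $H_\kappa=H-i\kappa\dot X+O(\kappa^2)$. Let $z=E+i\epsilon$ with $\epsilon>0$, let $\|\psi\|=1$, and suppose that $f=(H_\kappa-z)\psi$ has norm at most $\kappa$. The imaginary part of $\langle\psi,f\rangle$ gives
\[
\kappa\langle\psi,\dot X\psi\rangle+\epsilon\le\|f\|+C\kappa^2\;.
\]
Therefore $\epsilon\le C\kappa$ and $\|(H-E)\psi\|\le C\kappa$. By (\ref{eq:mourre}), $\|f\|\ge c\kappa$ whenever $0<\kappa\le\kappa_0$, for a small $\kappa_0$. We conclude that $\|(H_\kappa-z)^{-1}\|\le C/\kappa$. The choices $\kappa=\kappa_0$ and $\kappa=\kappa_0/(1+d)$ give the first two bounds in (\ref{eq:mir}).

Let $\varphi(x)=e^{ik_\omega x_1}\xi_\omega(k_\omega;x_2)$ be an unpaired mode. It is annihilated by every $U_j^\circ$, so $H^\circ\varphi=E_0\varphi$. It follows that $\|(H^\circ-E_0-i\epsilon)e^{-\epsilon|x_1-j|}\varphi\|\le C\sqrt\epsilon$ for $\epsilon\le1$. Since $\|p_j\varphi\|\ge c$, the resolvent $G^\circ=(H^\circ-E_0-i\epsilon)^{-1}$ satisfies
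\[
\tr p_j\im G^\circ\ge\epsilon\|p_jG^\circ\|^2\ge c\;.
\]
The resolvent identity for the operators weighted with $\kappa_0$ gives $\|p_j(G-G^\circ)p_j\|\le C\eta$. This proves the last bound in (\ref{eq:mir}), after reducing $\eta$.

\emph{Proof of b).} Let $I=[l,r]$. We may suppose that $U_j=U_j^\circ$ outside $I$. Let $\psi=G_I\pi_r\varphi$ with $\|\varphi\|=1$, extended by zero. By (\ref{eq:ward}), $(H-z)\psi=f_l+f_r$, where $f_l,f_r$ have norm at most $C$ and are supported on the columns $\{l-1,l\}$ and $\{r,r+1\}$. Consider the flux $\mathcal F(\psi)=\langle\psi,i[H,\pi_{(l,\infty)}]\psi\rangle$, a bounded quadratic form on the columns $l,l+1$. The equation for $\psi$ on the column $l$, and the equation for $Gf_l$ to the right of it, give
\[
\mathcal F(\psi)=-2(1+\im z)\|\pi_l\psi\|^2\;,\qquad \mathcal F(Gf_l)=2\,\im z\,\|\pi_{(l,\infty)}Gf_l\|^2\ge0\;.
\]
By a), on these two columns $Gf_l$ is bounded and $\psi-Gf_l=Gf_r$ is $O(e^{-c|I|})$. Hence $\|\pi_l\psi\|^2\le Ce^{-c|I|}$.
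\end{proof}

Finitely many of the intervals $|E-E_0|<\eta$ cover $[-\delta,\delta]$. So in the next two proofs we can fix $E_0$.

\begin{prop}[Upstream decay.]\label{prp:dec}
For all $z\in\cD$ and all finite intervals with $|I|\ge C$, we have $\PP(T_I\le e^{-c|I|})\ge1/2$.
\end{prop}

\begin{proof}
Condition on the indicators of all the $\cM_j$. The $U_j$ remain independent, with uniformly bounded densities. Place in $I$ about $|I|/(2\ell)$ intervals of length $\ell$, at distance at least $2$ from each other and from $\partial I$. Let $I_1<\dots<I_n$ be those on which all the $\cM_j$ hold. Apply (\ref{eq:fac}) with $I'=I_n$, then to the first factor with $I'=I_{n-1}$, and so on. By Proposition \ref{prp:mir} b),
\[
T_I\le(Ce^{-c\ell})^n\prod_{i=0}^nX_i\;,
\]
where each $X_i$ is the norm of a Green function between two sets of at most two columns. By (\ref{eq:apr}), the conditional mean of $\log^+X_i$ is at most a constant $C_1$, independent of $\ell$. Thus $\sum_i\log^+X_i\le4C_1(n+1)$ with conditional probability at least $3/4$. Fix $\ell$ so that $Ce^{-c\ell}\le e^{-8C_1-1}$. On this event $T_I\le e^{-n}$ if $n\ge1$. Finally, by Chebyshev's inequality, $n\ge c|I|$ with probability tending to one.
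\end{proof}

\subsection{Absence of narrow resonances}

The tail $1/s$ in (\ref{eq:apr}) is the one produced by localized eigenstates. The unpaired modes improve it.

\begin{prop}[Improved tail bound.]\label{prp:tail}
There is $\theta>0$ such that $\PP(\|p_jG(z)p_j\|>s)\le Cs^{-1-\theta}$ for all $z\in\cD$ and $s>0$.
\end{prop}

\begin{proof}
Let $g=p_jGp_j$ and $F=\tr\im g>0$.

\emph{Step 1: $F$ is rarely small.} We show that, for some $\theta_1\in(0,1]$,
\begin{equation}\label{eq:small}
\PP(F\le u)\le Cu^{\theta_1}\;.
\end{equation}
Let $I=[l,r]=[j-n,j+n]$ with $n\ge3$, and $\cM=\bigcap_{i\in I}\cM_i$. On $\cM$, let $\widehat G$ be the Green function obtained by replacing $U_i$ with $U_i^\circ$ outside $I$. We express $\pi_IGp_j$ through $\widehat G$, with boundary terms at the two ends of $I$. By (\ref{eq:mir}),
\[
\|g-p_j\widehat Gp_j\|\le Cn\,\|\pi_{\{l-1,l\}}G\pi_j\|+Ce^{-cn}\|\pi_{\{r,r+1\}}G\pi_j\|\;.
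\]
To the first term we apply (\ref{eq:fac}) with $I'=[l+1,j-1]$, and Proposition \ref{prp:mir} b). Then (\ref{eq:apr}) and the Cauchy--Schwarz inequality give $\EE(\|g-p_j\widehat Gp_j\|^{1/4}\,|\,\cM)\le Ce^{-cn}$. By the last bound in (\ref{eq:mir}), $\PP(F<c_0\,|\,\cM)\le Ce^{-cn}$ for some $c_0>0$. Let $\PP_I$ and $\EE_I$ refer to the variables in $I$ only. Outside an event of probability $Ce^{-cn}$ for the other variables,
\begin{equation}\label{eq:pos}
\PP_I(F\ge c_0)\ge\tfrac12\PP(\cM)\ge e^{-Cn}\;.
\end{equation}

Fix the variables outside $I$. By the Schur formula and Cramer's rule, $F$ is a ratio of two strictly positive polynomials in $(U_i)_{i\in I}$, of degree at most $2M$ in each $U_i$. Let $\Phi$ be either of them, and regard it first as a function of one $U_i$, on a ball containing the support of the law. By the Remez inequality in several variables (see \cite{CW}), the set where $\Phi\le u\sup\Phi$ has measure at most $Cu^{1/(2M)}$. So there is $\beta>0$ such that, uniformly in the other variables,
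\[
\EE_i\,e^{2\beta|\log\Phi-\EE_i\log\Phi|}\le C\;,
\]
where $\EE_i$ integrates over $U_i$. Now reveal the variables in $I$ one at a time. The $i$-th martingale difference of $\log\Phi$ is an average of $\log\Phi-\EE_i\log\Phi$ over the later variables. By Jensen's inequality it satisfies the same bound, conditionally on the earlier ones. Multiplying these bounds, and using the Cauchy--Schwarz inequality for the two polynomials, we get
\[
\EE_I\,e^{\beta|\log F-\EE_I\log F|}\le e^{Cn}\;.
\]
If (\ref{eq:pos}) holds, this forces $\EE_I\log F\ge-Cn$, and then $\PP_I(F\le u)\le e^{Cn}u^\beta$. Altogether $\PP(F\le u)\le Ce^{-cn}+e^{Cn}u^\beta$. Taking for $n$ a small multiple of $\log(1/u)$ proves (\ref{eq:small}).

\emph{Step 2: a large $g$ requires an additional coincidence.} Let $s$ be large and $m=s^{1/(4M+6)}$. Let $g'$ be defined as $g$, with $U_j$ replaced by an independent copy $U_j'$. With $\Delta=U_j-U_j'$ we have $g=g'-g'\Delta g$. The event
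\[
\mathcal E=\{\|g'\|\le m\;,\ \tr\im g'\ge1/m\}
\]
does not involve $U_j$. By (\ref{eq:apr}) and (\ref{eq:small}), $\PP(\mathcal E^c)\le Cm^{-\theta_1}$. Integrating over $U_j$ first, we get
\begin{equation}\label{eq:Ec}
\PP(\{\|g\|>s\}\cap\mathcal E^c)\le Cm^{-\theta_1}s^{-1}\;.
\end{equation}
Now fix all the variables except $U_j$, and suppose that $\mathcal E$ holds. There is a unit vector $e$ with $\im g'\ge(Mm)^{-1}|e\rangle\langle e|$. If $\|g\|>s$, there is a unit vector $\psi=gf$ with $\|f\|<1/s$. Put $y_0=\Delta\psi$. Then $\|\psi+g'y_0\|\le m/s$, and in particular $\|y_0\|\ge c/m$. Since $\langle y_0,\psi\rangle$ is real, we also have $\langle y_0,\im g'\,y_0\rangle\le Cm/s$. Consider the random set
\[
\mathcal Y=\Big\{y\in\C^M:\ \|y\|\le C,\ \ |\langle e,y\rangle|\le\frac{Cm}{\sqrt s},\ \ \|g'y\|\ge\frac14,\ \ \|y+\Delta g'y\|\le\frac{Cm}s\Big\}\;.
\]
If $\|g\|>s$, it contains the $s^{-1}$-neighborhood of $\{uy_0:u\in\C,\ 1/2\le|u|\le1\}$. Its volume is then at least $cm^{-2}s^{-(2M-2)}$.

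On the other hand, for fixed $y$ with $\|g'y\|\ge1/4$, the real-linear map $U_j\mapsto U_jg'y$ has $2M-1$ singular values bounded away from zero. So the last condition in the definition of $\mathcal Y$ has probability at most $C(m/s)^{2M-1}$. The first two conditions define a set of volume at most $Cm^2/s$. By Fubini's theorem and Markov's inequality,
\[
\PP(\{\|g\|>s\}\cap\mathcal E)\le C\,\frac{(m^2/s)(m/s)^{2M-1}}{m^{-2}s^{-(2M-2)}}=Cm^{2M+3}s^{-2}=Cs^{-3/2}\;.
\]
Together with (\ref{eq:Ec}), this proves the proposition.
\end{proof}

\subsection{One-way segments}

\begin{prop}[Probability of one-way segments.]\label{prp:seg}
Let $N$ be large enough, and $\kappa=N^{-3/4}$. There is $c_N>0$ with the following property. For every interval of $5Nn$ columns, $n\ge1$, there is an event of probability at least $2^{-n}$, depending only on the disorder in the interval, on which this disorder extends to a configuration $(U_j^\sharp)_{j\in\Z}$, in the support of the law, whose Hamiltonian satisfies
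\begin{equation}\label{eq:ow}
\|(H_\kappa^\sharp-z)\psi\|\ge c_N\|\psi\|\qquad\text{for all }\psi\text{ and all }z\in\overline{\cD}\;.
\end{equation}
\end{prop}

On this event we call the interval a \emph{one-way segment}. Its attenuation factor is $e^{-5N^{1/4}n}$, which is much smaller than $2^{-n}$.

\begin{proof}
\emph{Non-resonance.} Let $\epsilon=N^{-\gamma}$. We call an interval $I$ of $10N$ columns non-resonant if
\[
\|(H-E)\psi\|\ge\epsilon\|\psi\|\qquad\text{for all }\psi\in{\rm Ran}\,\pi_I\text{ and }E\in[-\delta,\delta]\;.
\]
This depends only on the disorder in $I$. Suppose that a unit vector $\psi$ violates it. By (\ref{eq:D}) and the bulk gap, $\|p\psi\|\ge c$, so $\|p_j\psi\|^2\ge c/N$ for some $j\in I$. Take $z=E'+i\epsilon$, with $E'$ the point closest to $E$ in an $\epsilon$-net of $[-\delta,\delta]$. Then $\|(H-z)\psi\|\le3\epsilon$, and
\[
\|p_jG(z)p_j\|\ge\epsilon\|p_jG(z)\|^2\ge c/(\epsilon N)\;.
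\]
By Proposition \ref{prp:tail}, the probability of a violation is at most $CN\epsilon^{-1}(\epsilon N)^{1+\theta}$. We fix $\gamma$ so that this tends to zero as $N\to\infty$.

Let $I'$ be a subinterval of a non-resonant interval, and $\psi=G_{I'}(z)f$. We have $\im z\|\psi\|^2+\|\pi_{\partial I'}\psi\|^2\le\|f\|\|\psi\|$, and hence $\epsilon\|\psi\|\le\|f\|+C(\|f\|\|\psi\|)^{1/2}$. Therefore
\begin{equation}\label{eq:poly}
\|G_{I'}(z)\|\le CN^{2\gamma}\;,\qquad z\in\cD\;.
\end{equation}

\emph{Good pairs.} Divide $\Z$ into boxes of $N$ columns, and group them into blocks of five boxes. Call a pair of adjacent blocks good if their union is non-resonant, and if each of its ten boxes $I$ satisfies $T_I(z)\le e^{-N^{1/3}}$ for all $z\in\cD$.

A box $I$ contains at least $\sqrt N/2$ disjoint intervals of length $\lfloor\sqrt N\rfloor$ that avoid $\partial I$. Fix $z$. By Proposition \ref{prp:dec} and independence, one of them has transmission at most $e^{-c\sqrt N}$, except with probability $2^{-\sqrt N/2}$. In the non-resonant case, (\ref{eq:fac}) and (\ref{eq:poly}) then give $T_I(z)\le CN^{4\gamma}e^{-c\sqrt N}$. Also, $T_I$ is Lipschitz in $z$, with constant $CN^{4\gamma}$. A union bound over a net of $\cD$ with mesh $e^{-2N^{1/3}}$ shows that a pair is good with probability at least $0.99$, for $N$ large.

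\emph{Extension.} Call a configuration of one block regular if, on each of its two sides, an independent block forms a good pair with it with probability at least $0.9$. By Markov's inequality a block is regular with probability at least $0.8$. Given a regular block, its neighbor on a prescribed side is regular and forms a good pair with it with probability at least $0.7$. So, with probability at least $2^{-n}$, $n$ consecutive blocks are regular and all their adjacent pairs are good. Such a configuration can be continued indefinitely in both directions, keeping all pairs good. Let $H^\sharp$ correspond to one continuation.

\emph{The weighted bound.} Let $I_i$ be the boxes and $\widetilde I_i=I_{i-2}\cup\dots\cup I_{i+2}$. Let $\psi$ be supported on finitely many columns, $f=(H^\sharp-z)\psi$, and $m_i=\|\pi_{I_i}\psi\|$. Then $\pi_{\widetilde I_i}\psi=G_{\widetilde I_i}(\pi_{\widetilde I_i}f+f_l+f_r)$, with boundary terms $f_l,f_r$ on the two end columns. For $f$ and $f_l$ we use (\ref{eq:poly}). For $f_r$ we use (\ref{eq:fac}) with $I'=I_{i+1}$. This gives
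\[
m_i\le CN^{2\gamma}\big(\|\pi_{\widetilde I_i}f\|+m_{i-3}+m_{i-2}\big)+CN^{4\gamma}e^{-N^{1/3}}(m_{i+2}+m_{i+3})\;.
\]
Multiply by $e^{-\kappa Ni}$ and take the $\ell^2$ norm in $i$. As $\kappa N=N^{1/4}$, the terms containing $m$ on the right come with the factor
\[
CN^{2\gamma}e^{-2N^{1/4}}+CN^{4\gamma}e^{3N^{1/4}-N^{1/3}}\le\tfrac12\;.
\]
Hence $c_N\|e^{-\kappa x_1}\psi\|\le\|e^{-\kappa x_1}f\|$. This is (\ref{eq:ow}), by density and by continuity in $z$.
\end{proof}

\section{The one-sided Lieb--Robinson bound}\label{sec:LR}

We now restore the substrate and the interaction. Suppose that a dynamics $\tau$ is generated by $d\Gamma(\bH)+\mathcal P$, where $\mathcal P$ is a sum of even local terms acting on the sample. Put $\cG_{ab}(t)=\langle\delta_a,e^{-it\bH}\delta_b\rangle$. For $t$ of either sign, Duhamel's formula reads
\begin{equation}\label{eq:duh}
\tau_t(c_a)=c(e^{it\bH}\delta_a)+\int_0^tds\sum_b\cG_{ab}(t-s)\,\tau_s\big(i[\mathcal P,c_b]\big)\;,
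\end{equation}
where the sum runs over the sample only. We write $\cG^\sharp$ for the propagator of $\bH^\sharp$. We write $\cG^V$ for the propagator of $\bH_{\rm b}+V\chi_1$ on the plane, where $\chi_1$ projects onto the sites with $x_1\le0$ and their chains.

\begin{prop}[Time-integrable propagators.]\label{prp:prop}
For $N$ large and $|V|$ small,
\begin{align}
|\cG^\sharp_{ab}(t)|&\le C(1+t)^{-2}\,e^{\kappa(a_1-b_1)}e^{-c|a-b|}\;,&&t\ge0\;,\label{eq:Gs}\\
|\cG^V_{ab}(t)|&\le C(1+|t|)^{-2}\,e^{-c|a-b|}\;,&&t\in\R\;.\label{eq:GV}
\end{align}
The constants in (\ref{eq:Gs}) depend on $N$, but not on the configuration $U^\sharp$.
\end{prop}

\begin{proof}
Let $\im z\ge0$. Assumption \ref{assu2} leaves three cases. If $|\re z|\le\delta/2$, then either $\zeta(z)\in\overline{\cD}$ or $\im\zeta(z)>1$. If $\delta/2\le|\re z|\le E_*+1$, then $\im\zeta(z)\ge c$, by compactness. Otherwise $|\re\zeta(z)|\ge E_*+3/4$. When $\zeta(z)\in\overline{\cD}$ we use (\ref{eq:ow}). In all other cases $\zeta(z)$ is at a distance from the spectrum of $H^\sharp$ that is bounded below independently of $N$, and we use $\|H_\kappa^\sharp-H^\sharp\|\le C\kappa$. Thus $(H_\kappa^\sharp-\zeta(z))^{-1}$ is uniformly bounded.

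It remains bounded after a further conjugation with $e^{c|x-b|}$, for $c$ small. Its second derivative in $z$ is then $O((1+|z|)^{-3})$. By (\ref{eq:schur}), the weighted propagator is the inverse Laplace transform of this resolvent. Two integrations by parts give (\ref{eq:Gs}) for $t\ge1$. For $t\le1$ it suffices to note that the weighted operator $\bH^\sharp$ is bounded.

For $\cG^V$ the compressed resolvent is $(\Hb-\zeta(z-V\chi_1))^{-1}$. In all three cases $\zeta(z)$ stays away from the spectrum of $\Hb$, and $|\zeta(z-V)-\zeta(z)|\le C|V|$. So the same proof applies with $\kappa=0$. Negative times follow from $\cG_{ab}(-t)=\overline{\cG_{ba}(t)}$.
\end{proof}

Given a one-way segment $[l,r]$, let $\cH'$ be the interacting half-plane Hamiltonian with disorder $U_j$ for $j\le r$ and $U_j^\sharp$ for $j>r$. Let $\tau'$ be its dynamics. Nothing is assumed about the disorder to the left of $l$.

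\begin{prop}[Confinement by a one-way segment.]\label{prp:conf}
There are $\lambda_N,C_N>0$ such that, for $|\lambda|\le\lambda_N$ and for every even local observable $A$ of the sample supported in $x_1<l$,
\begin{equation}\label{eq:conf}
\|[\tau_t'(A),c_a^\#]\|\le C_N\|A\|\,e^{-\kappa(a_1-l)}\qquad\text{for all }t\ge0\text{ and all }a\;.
\end{equation}
\end{prop}

\begin{proof}
Let $\|A\|=1$ and $u_a(t)=\max_\#\|[A,\tau'_{-t}(c_a^\#)]\|$. Use (\ref{eq:duh}) at time $-t$, with $\bH=\bH^\sharp$ and
\[
\mathcal P=\lambda\mathcal V+\sum_{j<l}d\Gamma(U_j-U_j^\sharp)\;.
\]
The even observable $A$ commutes with the fields outside its support, including those of the substrate. The second part of $\mathcal P$ contributes only for $b_1<l$, and there we bound the commutator by a constant. The operator $[\mathcal V,c_b]$ is a polynomial in the fields within a fixed distance $d_0$ of $b$, and we apply the Leibniz rule to it. We get
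\[
u_a(t)\le2\sum_{b_1<l}|\cG^\sharp_{ba}(t)|+C\int_0^tds\sum_b|\cG^\sharp_{ba}(t-s)|\Big(\mathbf 1_{b_1<l}+|\lambda|\max_{|b'-b|\le d_0}u_{b'}(s)\Big)\;.
\]
The quantity $m(t)=\sup_{0\le s\le t}\sup_ae^{\kappa(a_1-l)}u_a(s)$ is finite, by the usual Lieb--Robinson bound. Since $\mathbf 1_{b_1<l}\le e^{-\kappa(b_1-l)}$, the estimate (\ref{eq:Gs}) gives $m(t)\le C_N+C_N|\lambda|m(t)$. For small $|\lambda|$, $m(t)$ is therefore bounded uniformly in $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LR}]
Let $n=\lfloor\frac12\log_2R\rfloor$. For a large integer $R$, the interval $(-R,0)$ contains at least $R^{3/4}$ disjoint intervals of $5Nn$ columns. They are one-way segments independently, each with probability at least $R^{-1/2}$. The probability that none is one-way is at most $\exp(-R^{1/4})$. By the Borel--Cantelli lemma, almost surely there is a one-way segment $[l,r]\subset(-R,0)$ for all large $R$. If $N$ is fixed large enough, depending on $\alpha$, then
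\begin{equation}\label{eq:gain}
e^{-\kappa(r-l)}\le R^{-\alpha-1}\;.
\end{equation}
The true Hamiltonian differs from $\cH'$ by bounded quadratic terms at the sites $(j,0)$ with $j>r$. By Duhamel's formula, (\ref{eq:conf}) and (\ref{eq:gain}),
\[
\|\tau_t(A)-\tau_t'(A)\|\le\int_0^t\|[\cH-\cH',\tau_s'(A)]\|\,ds\le C_N\,t\,R^{-\alpha-1}\|A\|\;.
\]
Combining this with (\ref{eq:conf}) for $a_1\ge0$ proves the theorem.
\end{proof}

\section{The bulk current}\label{sec:bulk}

Let $\cH_{\rm b}^V=d\Gamma(\bH_{\rm b}+V\chi_1)+\lambda\mathcal V$ be the Hamiltonian on the plane. Let $\tau_{{\rm b},t}^V$ be its dynamics, and $\varrho^V$ one of its ground states. In this section $w$ may be replaced by any kernel $w'$ with $|w'_{ab}|\le|w_{ab}|$. We always take $|\lambda|$ and $|V|$ small, with $|V|\le\delta_0/2$.

\subsection{Locality and relaxation}

\begin{prop}[Locality, uniformly in time.]\label{prp:loc}
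Let $B$ be the ball of radius $d$ around $a$, together with its chains. Consider two Hamiltonians whose terms acting on $B$ are the same as those of $\cH_{\rm b}^V$. Their dynamics satisfy $\|\tau_t^{(1)}(c_a)-\tau_t^{(2)}(c_a)\|\le Ce^{-cd}$ for all $t\in\R$.
\end{prop}

\begin{proof}
Let $\bH=\bH_{\rm b}+V\chi_1$, and let $b$ be an orbital of the sample in $B$. Differentiating $\tau_s^{(i)}(c(\mathbf 1_Be^{i(t-s)\bH}\delta_b))$ in $s$, we get
\[
\tau_t^{(i)}(c_b)=c(\mathbf 1_Be^{it\bH}\delta_b)+\lambda\int_0^tds\sum_{b'\in B}\cG^V_{bb'}(t-s)\,\tau_s^{(i)}\big(i[\mathcal V,c_{b'}]\big)+O\big(e^{-c\,{\rm dist}(b,B^c)}\big)\;.
\]
The error comes from $[\bH,\mathbf 1_B]$, which involves only orbitals of the sample at the boundary of the ball, and it is bounded by (\ref{eq:GV}). The first term is the same for $i=1,2$. Hence $D_b=\sup_t\|\tau_t^{(1)}(c_b)-\tau_t^{(2)}(c_b)\|$ satisfies
\[
D_b\le Ce^{-c\,{\rm dist}(b,B^c)}+C|\lambda|\sum_{b'}e^{-c|b-b'|}D_{b'}\;.
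\]
This holds trivially outside $B$, since $D_b\le2$. For small $|\lambda|$ it gives $\sup_be^{(c/2){\rm dist}(b,B^c)}D_b\le C$.
\end{proof}

On a ball to the left of the step, the voltage can be removed by subtracting $V$ times the total particle number from the Hamiltonian. This does not change the evolution of $j_{xy}$. So, for a bond of the bar at distance $d$ from the edges,
\begin{equation}\label{eq:far}
\|\tau_t^V(j_{xy})-\tau_t^0(j_{xy})\|\le Ce^{-c\min(|x_1|,d)}\;.
\end{equation}
The same holds on the plane, with $d=\infty$.

\begin{prop}[Relaxation.]\label{prp:rel}
Consider a bond $(x,y)$ with $x_1$ fixed. Let $\varrho$ be a ground state of a bar whose edges are at distance at least $d$ from $x$, extended in any way to a state on the plane. Alternatively, let $\varrho$ be a ground state of any of the plane Hamiltonians above, and $d=\infty$. Then, uniformly in $\varrho$ and $x_2$,
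\[
\varrho\big(\tau_{{\rm b},t}^V(j_{xy})\big)-\varrho^V(j_{xy})\to0\qquad\text{as }t,d\to\infty\;.
\]
\end{prop}

\begin{proof}
Let again $\bH=\bH_{\rm b}+V\chi_1$. With $\mathcal P=\lambda\mathcal V$, (\ref{eq:duh}) is a fixed point equation for the family $(\tau^V_{{\rm b},t}(c_a))_{a,\,t\ge0}$. By (\ref{eq:GV}) it is a contraction on the families of operators of norm at most $2$. We truncate the iteration, the sums and the time integrals. In this way $\tau_{{\rm b},t}^V(j_{xy})$ is approximated in norm, to any given precision, by integrals of products of the fields $c^\#(e^{i(t-u)\bH}\delta_b)$. The number of factors, the total weight, $u$ and $|b-x|$ are all bounded independently of $t$. As $\varrho^V$ is stationary, it suffices to show that such products have asymptotically the same expectation in $\varrho$ and in $\varrho^V$.

The sample component of $e^{it\bH}\delta_b$ tends to zero. Its component on the chain at $b'$, where the potential is $V'\in\{0,V\}$, is
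\[
i\,e^{it(K+V')}\int_0^te^{-is(K+V')}\phi\;\cG^V_{b'b}(-s)\,ds\;.
\]
By (\ref{eq:GV}), for large $t$ the vector $e^{it\bH}\delta_b$ is therefore as close as we wish to a finite sum of vectors $e^{it(K+V')}f$, with $f$ fixed, on chains at a bounded distance from $b$.

Consider one such chain in any of our ground states. Let $\Omega$ be the GNS vector, $\mathcal L\ge0$ the generator, and $V''$ the potential of the chain in the corresponding Hamiltonian. For $f$ in the positive spectral subspace of $K$, put $f_s=e^{-s(K+V'')}f$. The derivative of $e^{-s\mathcal L}c(f_s)\Omega$ is $\langle f_s,\phi\rangle e^{-s\mathcal L}c_{b'}\Omega$, and $\|f_s\|\le e^{-s\delta_0/2}\|f\|$. Hence
\[
\|c(f)\Omega\|\le\int_0^\infty|\langle f_s,\phi\rangle|\,ds\;.
\]
If $f$ is replaced by $e^{itK}f$, the right side tends to zero as $t\to\infty$, by the Riemann--Lebesgue lemma and dominated convergence. In the same way $\|c^*(e^{itK}f)\Omega\|\to0$ for $f$ in the negative subspace. We now normal order a product of fields with respect to the Fermi sea of the chains. Only the constant term survives in the limit, and it does not depend on the state.
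\end{proof}

In particular, if two plane Hamiltonians agree on the ball of radius $d$ around $x$, the expectations of $j_{xy}$ in their ground states differ by at most $Ce^{-cd}$. To see this, evolve $j_{xy}$ with both dynamics in the ground state of the first one, and use Propositions \ref{prp:loc} and \ref{prp:rel}. Similarly, (\ref{eq:far}) gives
\begin{equation}\label{eq:farst}
|\varrho^V(j_{xy})-\varrho^0(j_{xy})|\le Ce^{-c|x_1|}\;.
\end{equation}

\subsection{The Hall current along the voltage step}

\begin{prop}[Universality of the bulk current.]\label{prp:hall}
The current
\[
\mathcal J(V)=\sum_{x_2=h,\ y_2=h-1}\big(\varrho^V(j_{xy})-\varrho^0(j_{xy})\big)
\]
does not depend on $h$ or on $\lambda$. It satisfies $\mathcal J(V)=\sigma V+O(V^2)$, with $\sigma$ real and $|\sigma|=|\Ch|/2\pi$.
\end{prop}

\begin{proof}
The current leaving a rectangle vanishes in both ground states. By (\ref{eq:farst}), the vertical sides do not contribute to the difference when they are sent to infinity. So $\mathcal J$ does not depend on $h$, for any kernel $w'$. Take $w'_{ab}=w_{ab}\mathbf 1(a_2,b_2\le0)$. By locality and dominated convergence, the sum tends to the value for the kernel $w$ as $h\to-\infty$, and to the value for $\lambda=0$ as $h\to+\infty$. These two values are therefore equal.

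Let $\lambda=0$. The ground state is quasi-free, given by the Fermi projection of the gapped operator $\bH_{\rm b}+V\chi_1$. Let $P_V$ be the compression of this projection to the sample, and $\chi_2=\mathbf 1(x_2\ge h)$. Then
\[
\mathcal J(V)=-i\,\tr[\Hb,\chi_2](P_V-P_0)\;.
\]
With $\mathbf R$ the resolvent of $\bH_{\rm b}+V\chi_1$, the derivative of the Fermi projection is a contour integral of $\mathbf R\chi_1\mathbf R$. This may be replaced by $\mathbf R[\chi_1,\mathbf R]$, since $\mathbf R^2$ integrates to zero. By the Combes--Thomas estimate, the kernels of the first two derivatives of $P_V$ decay exponentially away from the diagonal and away from the line $x_1=0$. Thus $\mathcal J(V)=\sigma V+O(V^2)$, with $\sigma=-i\,\tr[\Hb,\chi_2]\dot P$ and
\[
\dot P=\partial_VP_V\big|_{V=0}=\int\frac{dk_0}{2\pi}\,\zeta'(ik_0)\,(\Hb-\zeta(ik_0))^{-1}\chi_1(\Hb-\zeta(ik_0))^{-1}\;.
\]
As $\nu$ is even, $\zeta$ maps the imaginary axis to itself. The change of variables $ik_0'=\zeta(ik_0)$ removes the substrate from this formula. So $\dot P$ is the derivative of $\mathbf 1(\Hb+V\chi_1<0)$. It is off-diagonal with respect to $P$, and $[\Hb,\dot P]=-[\chi_1,P]$. In the formula for $\sigma$ we can then replace $\chi_2$ by its off-diagonal part $\chi_2^{\rm od}=[[\chi_2,P],P]$. This operator is localized near the line $x_2=h$, so the trace is cyclic, and
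\[
\sigma=i\,\tr\chi_2^{\rm od}[\Hb,\dot P]=-i\,\tr\chi_2^{\rm od}[\chi_1,P]=-i\,\tr P\big[[P,\chi_1],[P,\chi_2]\big]\;.
\]
Up to a sign convention, the last expression is $\Ch/2\pi$ \cite{ASS}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix $N$ as in the proof of Theorem \ref{thm:LR}, with $\alpha=12$, for both edges. Choose $\lambda_0$ and $V_0\le\delta_0/2$ so that the results of Sections \ref{sec:LR} and \ref{sec:bulk} apply. Let $R=\lfloor t^{1/4}\rfloor$. Almost surely, for all large $t$, the lower edge has a one-way segment $[l,r]\subset(-R,0)$ satisfying (\ref{eq:gain}). After the reflection $x\mapsto(-x_1,W-x_2)$, the same is true for the upper edge. Let $h=\lceil W/2\rceil$ and
\[
Z=\{x_2<h,\ x_1\le-R-1\}\cup\{x_2\ge h,\ x_1\le R+1\}\;.
\]
The bonds contributing to $J_Z$ form a lower vertical part, an upper vertical part, and a horizontal part going from the row $h$ to the row $h-1$. Since $\langle\tau_s^0(J_Z)\rangle=0$,
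\begin{equation}\label{eq:split}
\langle\tau_s^V(J_Z)\rangle=\sum_{x\in Z,\,y\notin Z}\big\langle\tau_s^V(j_{xy})-\tau_s^0(j_{xy})\big\rangle\;.
\end{equation}

\paragraph{The vertical parts.} Let $A=j_{xy}$ belong to the lower vertical part. It commutes with $Q$. So $\tau_s^V(A)$ is also its evolution under the time-dependent Hamiltonian $\cH(s)=e^{isVQ}\cH e^{-isVQ}$, which differs from $\cH$ only by phases on the bonds that cross the step. We regard $\cH(s)$ as a Hamiltonian on the half-plane, by adding the terms of $\cH'$ that lie entirely above the row $W$. This does not affect $A$. For $0\le s\le t$, Duhamel's formula gives
\[
\|\tau_s^V(A)-\tau_s'(A)\|\le\int_0^s\big\|[\cH(s-u)-\cH',\tau_u'(A)]\big\|\,du\;.
\]
The difference $\cH(s-u)-\cH'$ is a sum of bounded local polynomials in the fields of the sample. There are two kinds of terms.

The first kind lies on the step or at the sites $(j,0)$ with $j>r$. By (\ref{eq:conf}) and (\ref{eq:gain}), these terms contribute at most $CWR^{-12}$ to the commutator.

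The second kind lies within a bounded distance of the row $W$. Let $a$ be an orbital there. By Proposition \ref{prp:loc}, $\tau'_{-u}(c_a)$ is within $Ce^{-cW}$ of the evolution of $c_a$ under those terms of $\cH'$ that act on the ball of radius $W/4$ around $a$, with its chains. That evolution commutes with $A$. We use this bound for $|a_1|\le C_2t$, with $C_2$ large, and the usual Lieb--Robinson bound for larger $|a_1|$. These terms contribute at most $Cte^{-cW}+Ce^{-t}$.

The dynamics $\tau'$ does not depend on $V$, and the estimate holds also for $V=0$. There are at most $CW$ bonds in the lower vertical part. Their total contribution to (\ref{eq:split}) is therefore at most
\[
CWt\,\big(WR^{-12}+te^{-cW}+e^{-t}\big)\;.
\]
This tends to zero, because $(\log t)^2\le W\le t^{1/2}$. The upper vertical part is treated in the same way.

\paragraph{The horizontal part.} Fix $n$. By (\ref{eq:far}), the bonds with $|x_1|>n$ contribute at most $Ce^{-cn}+CRe^{-cW}$ to (\ref{eq:split}). For the remaining bonds, Proposition \ref{prp:loc} replaces the dynamics of the bar by that of the plane, with an error $Ce^{-cW}$. By Proposition \ref{prp:rel}, each of them then contributes $\varrho^V(j_{xy})-\varrho^0(j_{xy})+o(1)$ as $s,W\to\infty$. We average over $s$, let $t\to\infty$, and then let $n\to\infty$ using (\ref{eq:farst}). We obtain
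\begin{equation}\label{eq:limZ}
\lim_{t\to\infty}\frac1t\int_0^t\langle\tau_s^V(J_Z)\rangle\,ds=\mathcal J(V)\;.
\end{equation}

\paragraph{Conclusion.} The set $Z$ differs from the left half of the bar by at most $CRW\le Ct^{3/4}$ sites. By (\ref{eq:def}) and (\ref{eq:limZ}),
\[
|\cI_{t,W}(V)-\mathcal J(V)|\le\frac{|V|}{\delta_0}\,|\cI_{t,W}(V)|+o(1)\qquad\text{as }t\to\infty\;.
\]
Since $|V|\le\delta_0/2$, this first gives $|\cI_{t,W}(V)|\le2|\mathcal J(V)|+o(1)$. Inserting this bound on the right side and using Proposition \ref{prp:hall}, we find
\[
\limsup_{t\to\infty}|\cI_{t,W}(V)-\sigma V|\le CV^2\;.
\]
By Proposition \ref{prp:def}, $V\cI_{t,W}(V)\ge0$ for all $V$. Hence $\sigma\ge0$, that is, $\sigma=|\Ch|/2\pi$. \qed

\end{document}
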